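# The maximal rank conjecture in arbitrary characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Hilbert function of a general Brill–Noether curve in any projective space, over an algebraically closed field of any characteristic.

## 1. Introduction

The *postulation* problem is one of the oldest problems about algebraic curves:

**Question.** How many independent hypersurfaces of a given degree contain a curve of a given type?

Noether studied it for space curves in 1882, and Severi proposed an answer for general curves in 1915. Brill–Noether theory says which curves should count as general. Fix an algebraically closed field $K$. Two facts hold in every characteristic (see [V, §2] and [LLV, §10]):

1. A general curve of genus $g$ has a nondegenerate map of degree $d$ to $\mathbb P^r$ exactly when $\rho=(r+1)d-rg-r(r+1)\ge0$.
2. In that case, exactly one component of the space of such maps dominates $\overline M_g$.

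The stable maps in this component are called *BN-curves*. For $r\ge3$ the general one is a smooth embedded curve.

**Conjecture 1.1** (Maximal Rank Conjecture). For a general BN-curve $C\subset\mathbb P^r$ with $r\ge3$, every restriction map $H^0(\mathcal O_{\mathbb P^r}(k))\to H^0(\mathcal O_C(k))$ is injective or surjective.

Hirschowitz proved this for rational space curves in 1981 [Hi]. Ballico and Ellia treated space curves and nonspecial curves [BE1, BE2]. The case of quadrics is due to Ballico [Ba] and to Jensen and Payne [JP], whose argument works in every characteristic. Larson proved the full conjecture over $\mathbb C$, in a series of papers ending with a computer verification [L1]. Since ranks can drop modulo $p$, his theorem does not settle positive characteristic, where to our knowledge the conjecture has remained open.

**Theorem 1.2.** *Conjecture 1.1 holds in every characteristic. Thus for $k\ge2$, the forms of degree $k$ vanishing on a general BN-curve make up a space of dimension*
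$$\max\Big\{0,\ \tbinom{r+k}{k}-(kd+1-g)\Big\}.$$

Following Hirschowitz and Larson, we degenerate $C$ to $C'\cup C''$ with $C''$ in a hyperplane $H$. The difficulty is that $C'\cap H$ is far from a general set of points. Larson handles this by including hyperplane sections of BN-curves in his inductive hypothesis. We instead build $C'$ from lines and rational normal curves, and use two new arguments.

1. The points contributed by the lines specialize to a grid adapted to any given linear system. They therefore behave like general points (Section 4.3).
2. The points contributed by the rational normal curves specialize onto secant lines of $C''$ (Section 4.2). The interpolation theorem of Larson and Vogt [LV] supplies enough such lines.

For BN-curves, our inductive hypothesis thus involves only added secant lines, and the numerical conditions can be checked by hand.

**Structure of the paper.** Section 2 contains preliminaries, and Section 3 sets up the induction. Sections 4 and 5 give the inductive argument for $r\ge4$. Sections 6 and 7 choose its parameters for nonspecial and special curves. Section 8 treats $r=3$.

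## 2. Preliminaries

### 2.1. Notation

Curves are stable maps, and unions are glued only at the specified points. We write RNC for a rational normal curve of degree $r$. Put $N(r,k)=\binom{r+k}k$, and let $h_k(X)$ be the dimension of the space of degree $k$ forms vanishing on $X$. It is upper semicontinuous.

A *type* in $\mathbb P^r$ is a pair $(d,s)$ with $g=d+s-r\ge0$ and $\rho=d-r(s+1)\ge0$. It is *special* if $s>0$. A curve of type $(d,s;t)$ is a general BN-curve, its *core*, together with $t$ general secant lines. We set
$$\chi_k=(k-1)(d+t)-s+r+1 .$$
For $g\le0$, a *curve of degree $d$ and genus $g$* is the union of a general rational curve of degree $d+g\ge1$ and $-g$ general lines. Here $\chi_k=kd+1-g$.

### 2.2. Results used

**Theorem 2.1.** *The following hold in every characteristic.*

(a) [LV, Theorem 1.2] *A BN-curve passes through $n$ general points if $(r-1)n\le(r+1)d-(r-3)(g-1)$, unless $(d,g,r)$ is $(5,2,3)$, $(6,4,3)$, $(7,2,5)$ or $(10,6,5)$.*

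(b) [JP, Theorem 1.1] *Conjecture 1.1 holds for $k=2$ and $s>0$.*

(c) [L3] *A general BN-curve in $\mathbb P^3$ has $h^0(N_C(-2))\le1$, unless $(d,g)$ is $(4,1)$, $(5,2)$, $(6,2)$, $(6,4)$, $(7,5)$ or $(8,6)$.*

By (a), a type $(d'',s'')$ in $\mathbb P^{r-1}$ passes through $n$ general points in each of these cases:
$$d''>2r-2\quad\text{and}\quad (r-2)n\le \tfrac{3r}{r-1}d''+(r-4)(r+1);\tag{2.1}$$
$$s''\le0,\quad d''>r+1\quad\text{and}\quad (r-2)n\le 4d''+r(r-4).\tag{2.2}$$

### 2.3. Attaching rational curves

Let $T=T_{\mathbb P^r}$. For a stable map $C$ with marked points $\Gamma$, let $\operatorname{Ob}(C,\Gamma)$ be the cokernel of $\operatorname{Ext}^1(\Omega_C(\Gamma),\mathcal O)\to H^1(T|_C(-\Gamma))$. For unramified maps this is $H^1(N_C(-\Gamma))$. If it vanishes, evaluation at $\Gamma$ is smooth at $C$.

It vanishes for an RNC with at most $r+3$ points, and for an irreducible rational curve of degree $\delta$ with at most $\delta+1$ points. Restricting to $A$ in a union $A\cup_\Delta B$ gives
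$$\operatorname{Ob}(A,\Gamma\cap A)=\operatorname{Ob}(B,\Delta+\Gamma\cap B)=0\ \Longrightarrow\ \operatorname{Ob}(A\cup B,\Gamma)=0.\tag{2.3}$$
Call a BN-curve *good* if $\operatorname{Ob}(C,\emptyset)=0$. Any nondegenerate $C$ with $H^1(T|_C)=0$ is good.

On an RNC, $T\simeq\mathcal O(r+1)^r$. So every type has a good *standard degeneration*: an RNC, together with secant lines and either $s$ RNCs that are $(r+2)$-secant or $-s$ lines that are $1$-secant. This shows that a general BN-curve $C$ has the following properties.

- $H^1(\mathcal O_C(k))=0$ for $k\ge2$, and also for $k=1$ if $s\le0$. Hence $h_k\ge N(r,k)-\chi_k$ for $k\ge 2$.
- $C$ passes through $r+3+\max(s,0)$ general points.
- $H^1(T|_C(-\Delta))=0$ for a general set $\Delta$ of $r+2$ points, or of $r+3$ points if $\rho\ge r$.

For the last claim, put $r+2$ points on the first RNC. Put the extra point on a $1$-secant line, or on an $(r+1)$-secant RNC replacing $r$ secant lines.

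The next lemma is in the spirit of [L2].

**Lemma 2.2.** *Let $C$ be good, and glue to it a genus $0$ stable map $R$ along $\Delta$, with $\operatorname{Ob}(R,\Delta)=0$. If $\#\Delta\le r+2$, or if $\#\Delta=r+3$ and $\rho(C)\ge r$, then $C\cup R$ is good.*

*Proof.* The union is unobstructed by (2.3). Since $R$ follows any deformation of $(C,\Delta)$, we may take $(C,\Delta)$ general. Then $H^1(T|_C(-\Delta))=H^1(T|_R)=0$. ∎

### 2.4. Restriction to a hypersurface

Let $\Sigma$ be a hyperplane or a smooth quadric surface.

**Lemma 2.3.** *Let $(C'',\Gamma)$ be general in an irreducible family of $n$-pointed curves in $\Sigma$ dominating $\Sigma^n$. Let $C_0'$ be a BN-curve through $\Gamma$, with no component in $\Sigma$, such that $\operatorname{Ob}(C_0',\Gamma)=0$ and $C_0'\cup C''$ is good. Then $C'_0\cup C''$ deforms to a BN-curve $C'\cup C''$ with $C'$ a general BN-curve and $(C'',\Gamma)$ general.*

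*Proof.* Let $M'$ parametrize deformations of $(C_0',\Gamma)$ with marked points on $\Sigma$. It is smooth over $\Sigma^n$, and the family of $(C'',\Gamma)$ is flat over $\Sigma^n$ at our point. So a component of their fibre product through our point dominates both factors. Moreover $M'$ is quasi-finite over the Brill–Noether component and has the same dimension. Finally, every generization of a good curve is a BN-curve. ∎

Fix $k$, and write $N=N(r,k)$ and $\chi=\chi_k(X)$. Call $X$ *maximal* if $h_k(X)=\max(0,N-\chi)$. Put
$$a=N(r,k-\deg\Sigma),\qquad b=N-a.$$
Suppose $X$ specializes to $X'\cup X''$, where $X''\subset\Sigma$ and $X'$ has no component in $\Sigma$. Put $\chi'=\chi_{k-\deg\Sigma}(X')$ and $\lambda=\chi-\chi'$. Call the splitting *admissible* if $\chi'=a$, or if $\chi'\le a$ and $\lambda\le b$. Restricting forms to $\Sigma$ gives Hirschowitz's criterion.

**Lemma 2.4.** *Suppose the splitting is admissible and $X'$ is maximal in degree $k-\deg\Sigma$. Suppose at most $\max(0,b-\lambda)$ independent sections of $\mathcal O_\Sigma(k)$ vanish on $X''\cup(X'\cap\Sigma)$. Then $X$ is maximal.*

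## 3. Overview

### 3.1. The inductive hypotheses

Define
$$z=\frac{N(r,k-1)}{k(k-1)},\qquad z_+=\frac{r+k}{r+1}\,z .$$
Thus $z_+$ is the value of $z$ for $(r+1,k)$. Let $S(r,k)=\binom{k-1}2$, except that $S(3,k)=\lfloor (k-2)^2/4\rfloor+1$ for $k\ge3$.

**Hypothesis $A(r,k)$.** Every type $(d,s;0)$ is maximal. So is every curve of genus $-k<g\le0$. If $r=3$, so is a curve of genus $-k$ with $\chi=N$.

**Hypothesis $B(r,k)$.** A type $(d,s;t)$ is maximal if $s\le0$, $\ 4t\le d+4$ and $\chi\le N-S(r,k)$.

**Hypothesis $C(r,k)$** (for $r\ge6$ and $5\le k\le r+1$). A special type $(d,s;t)$ is maximal if
$$t\le\tfrac{k-3}{k-1}z_+,\qquad \chi_k(\text{core})\ge N-(k-2)z_+,\qquad \chi\le N-(k-1)\big\lfloor\tfrac{k-1}2\big\rfloor .$$

We prove all three for $r\ge3$ and $k\ge2$, by induction on $r+k$. The case $k=1$ of Theorem 1.2 is nondegeneracy.

### 3.2. Base case: $k=2$

No quadric contains all secant lines of a nondegenerate curve. So adding a general secant line preserves maximality. By Theorem 2.1(b) and the standard degeneration, only $g\in\{0,-1\}$ remains. We induct on $r$, starting from rational plane curves.

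If $d\le r+g$, the components are rational normal curves with independent spans, and the claim is clear. Otherwise let $X'$ be an RNC (if $g=0$), or a line together with a rational curve of degree $r-2$ (if $g=-1$). Let $X''$ be a rational curve in a hyperplane $H$, attached at one point. Then $\chi'=a$ and $X'\cap H$ is general, so Lemma 2.4 applies.

### 3.3. Reductions

From now on $k\ge3$. Put $E=\chi-N$.

**(R1)** If $h_k=0$ for a subcurve of a degeneration, then $h_k=0$. So in proving $A(r,k)$ we may delete lines or RNCs from the standard degeneration while $E\ge 0$ persists. We may thus assume that $E\le k-1$ if $g\le0$, that $E\le k-2$ if $s\le0<g$, and that $E\le(k-1)r-2$ if $s>0$. In the last case
$$s\le s_+:=\Big\lfloor\frac{N-r-3}{(k-1)r-1}\Big\rfloor .$$

**(R2)** If $H^1(\mathcal O_X(k-2))=0$, surjectivity in degree $k-1$ implies surjectivity in degree $k$, by the base point free pencil trick. So for nonspecial types we may assume $\chi_{k-1}>N(r,k-1)-S(r,k-1)$. For $t=0$ we may assume $\chi_{k-1}>N(r,k-1)$; this also applies to special types when $k\ge4$.

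Inequalities below that bound $a$, $b$ or $z$ from below by a polynomial are checked at the smallest allowed pairs $(r,k)$. They persist because the binomial side grows faster.

## 4. Basic degenerations

In Sections 4–7 we take $r\ge4$ and $\Sigma=H$ a hyperplane. Then $a=k(k-1)z$ and $b=r(k-1)z$.

### 4.1. Lifting a curve from the hyperplane

**Lemma 4.1.** *Let $C''\subset H$ be general of type $(d'',s'')$. Let $Y$ be a general rational curve of degree at least $n$, glued to $C''$ at $n\ge\max(s'',0)+1$ general points. Then $C''\cup Y$ is good.*

*Proof.* These unions form an irreducible family, so it suffices to find one good degeneration. We use the exchange of a line and a curve of degree $r-1$ for an RNC, as in [LV, §5.3].

Degenerate $C''$ to a nonspecial BN-curve $B\subset H$ with $\max(s'',0)$ rational normal curves $R_i\subset H$, each $(r+1)$-secant to $B$. Degenerate $Y$ to a line $L_0\not\subset H$ meeting $B$, together with lines meeting $L_0$. One line $L_i$ meets each $R_i$, and the others meet $B$ at most once. This tree of lines smooths while passing through the gluing points.

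The curve $B\cup L_0$ is good, since $H^1(\mathcal O(1))=0$. Each $R_i\cup L_i$ is glued at a set $\Delta$ of $r+2$ points. Its normal bundle restricts on $R_i$ to an extension of $\mathcal O(r)$ by $\mathcal O(r+1)^{r-2}$, and on $L_i$ contains $\mathcal O(1)^{r-1}$. Hence $\operatorname{Ob}(R_i\cup L_i,\Delta)=0$. Now attach the pieces one at a time by Lemma 2.2. ∎

### 4.2. Moving points onto secant lines

**Lemma 4.2.** *Let a curve $C$ be smooth and transverse to $H$ at points $y_1,\dots,y_\nu$ in linear general position in $H$.*

(a) *Every point of $\overline{y_1y_2}$ is a limit of hyperplane sections of secant lines of $C$.*

(b) *Suppose $\nu=r+2$ and $2c\le\nu$, or $\nu=r+3$ and $c\le2$. Then any $r$ points on $\overline{y_1y_2}\cup\dots\cup\overline{y_{2c-1}y_{2c}}$ are a limit of hyperplane sections of RNCs that are $\nu$-secant to $C$.*

*Proof.* Use coordinates $(x,h)$ with $H=\{h=0\}$. The dilation $(x,h)\mapsto(x,h/\epsilon)$ fixes $H$ pointwise. As $\epsilon\to0$, it carries the branch of $C$ at $y_i$ to the line joining $y_i$ to $(0,1)$. By smoothness of evaluation, we may replace $C$ by these concurrent lines. Part (a) is then clear.

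For (b), choose nonzero $c_i$ and distinct $\tau_i$ with $\sum c_iy_i=0$. If $\nu=r+3$, require also $\sum c_i\tau_iy_i=0$. Then
$$\psi(\tau)=\prod_i(\tau-\tau_i)\cdot\sum_i\frac{c_iy_i}{\tau-\tau_i}$$
has degree at most $r$. For a general polynomial $h$ of degree $r$, the curve $(\psi,h)$ is an RNC meeting all $\nu$ lines. Its hyperplane section consists of $r$ arbitrary points of the curve $\psi$.

Take $\tau_i=\tau_i^0+\delta\tau_i^1$, where for each $i\le c$ the value $\tau^0_{2i-1}=\tau^0_{2i}$ is taken by no other $\tau^0_j$, and the $\tau_i^1$ are distinct. As $\delta\to0$, the point $\psi(\tau_{2i}^0+\delta\theta)$ tends to
$$\frac{c_{2i-1}y_{2i-1}}{\theta-\tau^1_{2i-1}}+\frac{c_{2i}y_{2i}}{\theta-\tau^1_{2i}},$$
which is a general point of the $i$th line.

Such $\tau_i$ clearly exist if $\nu=r+2$. If $\nu=r+3$, the relations among the $y_i$ form a $3$-dimensional space, and a nonzero relation has at most two zero coefficients. Take nonzero relations $u,v$ with $u_1=u_2=v_3=v_4=0$, and a general relation $w$. Put $c_i=u_i+\kappa v_i$ for general $\kappa$, and $\tau_i^0=u_i/c_i$, $\ \tau_i^1=w_i/c_i$. ∎

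### 4.3. Grids

The next argument is related to the distraction of monomial ideals. Choose affine coordinates on $H$, and let $e_1,\dots,e_{r-1}$ be the points at infinity on the axes.

**Lemma 4.3.** *Let $W$ be an $f$-dimensional space of polynomials on $\mathbb A^{r-1}$. There are $f$ points imposing independent conditions on $W$, indexed by the vertices of a rooted tree, such that:*

- *each point other than the root lies on a line joining its parent to some $e_i$;*
- *at least half of the vertices are leaves.*

*Proof.* The connected solvable group $(\operatorname{Aff}\mathbb A^1)^{r-1}$ has a fixed point $W_0$ in the orbit closure of $W$. It is spanned by monomials, with exponent set $A$. By translation invariance, $A$ is closed under replacing a coordinate by $0$.

The determinant of $(q^{\langle\alpha,\beta\rangle})_{\alpha,\beta\in A}$ has a unique term of top degree in $q$. So for general $q$, the points $(q^{\alpha_1},\dots,q^{\alpha_{r-1}})$ impose independent conditions on $W_0$. Hence a translate of them under the group does so on $W$.

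The parent of $\alpha\ne0$ is obtained by replacing its last nonzero coordinate by $0$. If $\alpha$ has children, choose one whose last nonzero coordinate has the largest possible index. That child is a leaf, because $A$ is closed under zeroing coordinates. So there are at least as many leaves as other vertices. ∎

## 5. The inductive argument

Let $X$ have type $(d,s;t)$. Choose types $X'=(d',s';t')$ in $\mathbb P^r$ and $X''=(d'',s'';t'')$ in $H$, and $n\ge1$, with
$$d=d'+d'',\qquad t=t'+t'',\qquad s=s'+s''+n-r .$$
Write $\chi''=\chi_k(X'')$, so that $\lambda=\chi''+d'+t'-n$. Put $m=s-s''$ and $\sigma=\max(s''+1,r)$. Assume either that $n\ge\sigma$, or that $n\le r$ and $s',s''\le0$.

If $m\le0$, put $\beta=x=0$. Otherwise put $\beta=\min\{\lfloor (n-\sigma)/r\rfloor,\lceil m/2\rceil\}$ and
$$x=\begin{cases}r\max(0,m-2\beta)&\text{if }k\le r,\\ r(\lceil m/2\rceil-\beta)&\text{if }k>r.\end{cases}$$
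Finally put
$$\varphi=d'-\max(n,r)-x,\qquad f=\varphi+\min(t',\varphi+1),\qquad w=x+\max(0,t'-\varphi-1).$$
We will place $f$ points on a grid and $w$ points on secant lines.

**Proposition 5.1.** *Suppose that $\varphi\ge0$, that the core of $X''$ passes through $n$ general points, that the splitting is admissible, and that $X'$ and $X''$ are maximal in degrees $k-1$ and $k$. If $w>0$, put $\epsilon=\max(f,\,b-\chi''-w)$ and suppose also:*

1. *$t''=0$, $\ n\ge r+3$, $\ 2\lceil w/(k-1)\rceil\le n$, and $\epsilon\ge k-2$;*
2. *$(d'',s'';i)$ is maximal whenever $i\le\lceil w/(k-1)\rceil$ and $\chi''+(k-1)i\le b-\epsilon+k-2$.*

*Then $X$ is maximal.*

*Proof.* Let $C''$ be the core of $X''$, with general points $\Gamma=\{y_1,\dots,y_n\}$. Build a curve $C_0'$ through $\Gamma$ in four stages.

- Start with a rational curve $Y$ of degree $\max(n,r)-r\beta\ge r$, through $n-r\beta$ points of $\Gamma$.
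- Add $\varphi$ lines, each joining two points of the curve built so far. If $m\le0$, glue $r-s'-\max(n,r)$ of them at one point only.
- Add $\beta$ RNCs, each through $r$ new points of $\Gamma$ and three points of $Y$. If $2\beta=m+1$, the last one meets $Y$ only twice.
- Add $x/r$ RNCs secant to the curve built so far. They are $(r+2)$-secant if $k\le r$. If $k>r$ they are $(r+3)$-secant, except for one $(r+2)$-secant if $m$ is odd.

Then $C_0'$ has type $(d',s')$, and $\operatorname{Ob}(C_0',\Gamma)=0$ by (2.3). Both $C_0'$ and $C_0'\cup C''$ are good, by Lemmas 4.1 and 2.2. Indeed, in each of them $\rho$ never increases after its first decrease, and its final value is nonnegative.

Add $t'$ secant lines to $C_0'$, and call the result $X_0'$. By Lemmas 2.3 and 2.4, it suffices to arrange that $X_0'\cap H\smallsetminus\Gamma$ imposes as many conditions as possible on the forms vanishing on $X''$. This is an open condition, so we may check it in a limit. If $n<r$, the $r-n$ further points of $Y\cap H$ are general, and we fix them first.

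*The $w$ points.* These come from the last stage and from $w-x$ of the secant lines. Let $w_0=\min\{w,\max(0,b-\chi''-f)\}$. Place $w_0$ of them, $k-1$ at a time, on $\overline{y_1y_2},\overline{y_3y_4},\dots$. Place the rest anywhere on the last line used, or on $\overline{y_1y_2}$ if $w_0=0$.

Any $r$ consecutive points lie on at most $1+\lceil (r-1)/(k-1)\rceil$ lines. This number is at most $(r+2)/2$, and at most $2$ if $k>r$. So Lemma 4.2 realizes this placement. If $w_0>0$, then $b-\chi''-w_0=\epsilon$. By (2), each line used imposes $k-1$ new conditions, so the $w_0$ points impose independent conditions.

*The $f$ points.* Let $W$ be the space of forms that remain. Shrink it, or enlarge it by polynomials of any degree, to dimension $f$. Apply Lemma 4.3 with $e_1,\dots,e_{r-1}\in Y\cap H$.

In the affine space $\mathbb P^r\smallsetminus H$, the curve $Y$ has the form $v+\sum\kappa_jp_j/(\tau-\tau_j)$. Here the $p_j$ are the points of $Y\cap H$, which span $H$, and the $\kappa_j$ are free. So as $Y$ varies, a chord of $Y$ meets $H$ in a general point. Use such a chord for the root. For every other vertex, use a line joining $Y$ to the parent's line. By Lemma 4.2(a) and induction along the tree, the grid is a limit of the resulting hyperplane sections.

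Take $\min(t',\varphi+1)\le\lceil f/2\rceil$ leaves as the remaining secant lines, and the other vertices as the $\varphi$ lines of $C_0'$. These $f$ points impose independent conditions on $W$, which completes the proof. ∎

**Remark 5.2.** Suppose $t=0$, $d'=n$, $m\ge0$ and $s''\ge0$. We may then use only $Y$ and $\lceil m/2\rceil$ RNCs from the third stage. No grid is needed, so it is enough that $\deg Y=n-r\lceil m/2\rceil$ be at least $s''+1$, and at least $2$ when $m\ge2$. The curve $C'$ is nonspecial, or is the rational curve $Y$.

## 6. Nonspecial curves

Let $D'=d'+t'$. A nonspecial $X'$ with $\chi'\le a$ has $D'\le (a-r-1)/(k-2)$. For $(r,k)\ne(4,3)$,
$$\frac{a-r-1}{k-2}\le\frac{3b}7 .\tag{6.1}$$

### 6.1. Curves with room to spare

We prove $B(r,k)$, and also $A(r,k)$ for nonspecial types with $E\le-(k-2)$. Put $S'=S(r,k-1)$ if $t>0$, and $S'=0$ if $t=0$. Then $E\le-S'-(k-2)$.

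Given a total degree $D''$ for $X''$, set
$$t''=\min(t,\lceil D''/5\rceil),\quad n=\min(g+1,r),\quad g'=\min(g+1-n,\ d'-r),\quad g''=g+1-n-g'.$$
The condition $4t\le d+4$ says $t\le\lceil(d+t)/5\rceil$, so both pieces inherit it. Start with the largest $D''$ for which $d''=r-1$, and increase $D''$ until $\chi'\le a-S'$. Each step lowers $\chi'$ by $k-1$ or $k-2$.

We must check three things: that $d'\ge r$ and $t'\le d'-r+1$ (so $w=0$), that $\lambda\le b$, and that $\chi''\le b-S(r-1,k)$. The first follows from $d'\ge(4r-1)/3$.

*Suppose $D''$ was increased.* Then $\chi'\ge a-S'-(k-2)$, so $\lambda\le b$. Since $\chi'\le(5k-6)d'/4+k-1$, we get $d'\ge(4r-1)/3$. Since $\chi'\le(k-1)D'+1$ and $a\ge(k-1)r+kS(r,k)+1$, we get $D'-n\ge S(r,k)\ge S(r-1,k)$. This gives the bound on $\chi''$.

*Suppose $D''$ was not increased.* By (R2), $(5k-6)d\ge4(a-S(r,k))$. This gives $d'\ge(4r-1)/3$, unless $k=3$ and $(r,d)$ is $(4,7)$, $(5,9)$, $(5,10)$ or $(6,12)$. In these cases $t'\le1,1,1,2$ respectively, which suffices. Also
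$$\chi''\le k(r-1)+1+(k-1)(r+3)/4\le 1+4b/7$$
for $(r,k)\neq(4,3)$, so the other two conditions follow from (6.1). For $(4,3)$ we have $\chi''\le12$, $\ D'-n\le8$ and $b=20$.

### 6.2. Negative genus with room to spare

A general rational curve has a general hyperplane section, so here we use Lemma 2.4 directly. Let $g<0$ and $E\le-(k-2)$. Take $X'$ of genus $g+1$ and of the largest degree $d'\le d-1$ with $\chi'\le a$. Let $X''$ consist of one line of $X$ and, if $d'<d-1$, a rational curve attached to the rational component of $X'$ at one point.

If $d'<d-1$, then $\chi'\ge a-(k-2)$, so $\lambda\le b$. Otherwise $\lambda=k+1+d'\le b$.

### 6.3. The remaining nonspecial curves

Now $t=0$ and $|E|\le k-1$. Among the pairs $(d',g')$ with $\chi'=a$, choose $g'$ largest subject to $g'\le\max(g,0)$ and $y:=d'-g'\ge r$. Then $g'\ge2-k$. Moreover, either $y\le r+k-3$ or $g-g'\le k-2$.

We have $kd''=b+E-d'+g-g'$. With (6.1) this gives $kd''\ge 4b/7-2(k-1)$, and hence
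$$d''\ge(r-2)k/2 .$$
For $(r,k)=(4,3)$ the same conclusion follows from $d'\le10$, with $d'\le7$ when $g<0$. So every nonspecial type of degree $d''$ passes through $r+k-3$ general points: use Section 2.3 if $k\le5$, and (2.2) if $k\ge6$.

- If $g,g'\ge0$, put $n=\max(1,y+s)\le r+k-3$. Then $s''\le0\le g''$, and Proposition 5.1 applies with $w=0$.
- If $g'<0\le g$, then $g\le k-3\le d''-r+1$. Let $X''$ be nonspecial of genus $g$, attached once to each component of $X'$. The union has $H^1(\mathcal O(1))=0$, so it is a BN-curve.
- If $g<0$ and $g'\le g$, let $X''$ be a rational curve joining $g-g'$ lines of $X'$ to its rational component.
- If $g<g'\le0$, let $X''$ have genus $g-g'$, with its rational component attached to that of $X'$. This is possible because $d''\ge k$.

In the last three cases $X'\cap H$ is general, and Lemma 2.4 applies.

## 7. Special curves

### 7.1. Setup

Let $s>0$; the case $t>0$ arises only in $C(r,k)$. Put
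$$\tau=\max\Big\{0,\Big\lfloor\frac{N-\chi_k(\text{core})}{k-1}\Big\rfloor\Big\},\qquad D=d+\tau .$$
In this section $E$ denotes $(k-1)D-s+r+1-N$. Then $2-k\le E\le(k-1)r-2$, and $E\le0$ if $\tau>0$. Consequently
$$D\ge D_-:=\Big\lceil\frac{N-r-k+2}{k-1}\Big\rceil,\qquad (k-1)(rs+\tau)\le N+s-r-3,\qquad s\le s_+.\tag{7.1}$$
If $t>0$, then $t+\lfloor\frac{k-1}2\rfloor\le\tau\le\frac{k-2}{k-1}z_+$.

We will choose $(D',n,m)$ with
$$(k-2)D'+n-m+1=a,\tag{7.2}$$
and take $d'=D'-\tau$, $\ d''=D-D'$, $\ t'=t$, $\ s''=s-m$. Then
$$\chi'=a-(k-2)(\tau-t),\qquad \chi''=b+E-(D'-n).$$
So the splitting is admissible, and $\epsilon\ge D'-n-w$.

If $t>0$, then $\chi'\le a-S(r,k-1)$. If also $r\ge7$, then $4t+\tau\le\frac{(5k-14)(k+7)}{8(k-1)}z\le kz$. In that case $B(r,k-1)$ applies to $X'$ as soon as $s'\le0$ and $D'\ge kz$.

In Sections 7.2 and 7.4, the case $t=x=0$ and $d'<n$ is deferred to Section 7.5.

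### 7.2. The cases $r\ge7$ and $4\le k\le r$

Here $z\ge kr/3$. If $k\ge5$, then also $z\ge\max\{(8r-11)/3,\ 3(r+k-1)/2,\ k^2/2\}$.

Given $D'$, let $m\ge0$ be least with $d''\ge(r-1)(s+1-m)$, and define $n$ by (7.2). Raising $D'$ by one lowers $n$ by $k-2$ or $k-3$. So we can arrange
$$3z+r\le n<3z+r+k-2 .$$
If $m>0$, its minimality and $d\ge r(s+1)$ give
$$rm\le d'-s''+r-3,\qquad (r-1)m\le D'-D/r+r-2.\tag{7.3}$$

Write $D'=(k+1)z+y$, so that $(k-2)y=2z-1+m-n$. Since $D\ge(r+k)z-r$, (7.3) gives $m\le kz/r+y/(r-1)+1$ when $m>0$. It follows in all cases that
$$y<0,\qquad m\le kz/r+1,\qquad d''\ge(r-1)(z-1).$$
Hence $s'<0$ and $s''>0$, and (2.1) holds because $6z\ge(k+2)r$. From (7.2),
$$D'-n>\tfrac{k-1}{k-2}\big((k-3)z-r-k+1\big)\ge0,\tag{7.4}$$
and $D'\ge kz$ if $k\ge5$. Thus $\chi''\le b+(k-1)r$, which forces $s''+1\le5(z+1)/4$. In particular $n\ge\sigma$.

Suppose $x>0$. Then $\sigma=s''+1$ and $r\beta\ge n-\sigma-r+1$, so (7.3) gives
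$$\varphi\ge n-\sigma-3r+4\ge \tfrac74z-2r+\tfrac{11}4 .$$
For $k=4$ this contradicts $\varphi+r\le D'-n\le \frac32z+\frac{2z}r-\frac32r$. So $w=0$ when $k=4$. For $k\ge5$ it gives $\varphi\ge z$.

Suppose instead that $x=0$ and $t>0$. Then (7.4) gives $D'-n>\frac{k-1}{k-2}(k-\frac{11}3)z$. We have $\tau\le\frac98z$ if $k=5$, and $\tau\le2z$ always. Hence $\varphi\ge z/2$.

So whenever $w>0$ we have $\epsilon\ge D'-n-w\ge f\ge z$. Therefore $w\le(k-3)z-r$, and
$$\Big\lceil\frac w{k-1}\Big\rceil\le\frac{k-3}{k-1}z\le \frac n2,\qquad \chi''\ge b-(k-2)z,\qquad \epsilon-(k-2)\ge(k-1)\big\lfloor\tfrac{k-1}2\big\rfloor .$$
Thus $C(r-1,k)$ supplies condition (2) of Proposition 5.1.

### 7.3. Large $k$

We now treat the ranges in the following table, which also records lower bounds for $z$.

| $r$ | $4$ | $5$ | $6$ | $\ge7$ |
|---|---|---|---|---|
| range | $k\ge10$ | $k\ge9$ | $k\ge8$ | $k\ge r+1$ |
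| $z\ge$ | $(k^2+7k+18)/24$ | $0.22k^2$ | $0.47k^2$ | $0.95k^2$ |

Take $m=s$, so that $s''=0$. Solve (7.2) with
$$(2+\tfrac4r)z\le n<(2+\tfrac4r)z+k-2 .$$
We have $s\le\frac{(r+k)(k-1)}{(k-1)r-1}z\le\frac4r(k-1)z$. So (7.2) gives
$$(k-5)z\le D'-n\le(k-1)z,\qquad D'\ge kz,\qquad (r-1)z-2\le d''\le r(z+1).$$
Then (2.2) holds, because $(r+2)z\ge(r-2)(k-2)+8$. Also $\rho(d',s')\ge r(n-r)-d''\ge0$.

If $x>0$, then $n+x\le 2r-1+r\lceil s/2\rceil$. Combining this with (7.1) and (7.2),
$$\varphi>\Phi-\frac\tau2,\qquad\text{where}\quad\Phi=\Big(\frac{k-r+2}2-\frac1{k-2}\Big)z-\frac{5r}2 .$$
In particular $D'-n-x>\Phi$. We claim that if $w>0$, then
$$D'-n-w\ge S(r-1,k)+k-2.\tag{7.5}$$

Suppose first that $w=x$. The bounds in the table show that $\Phi$ is at least the right side, except for $(r,k)=(4,10)$ and $(4,11)$. For $(4,11)$ we need $30$, and $\Phi>29$. For $(4,10)$ we need $25$. There $n\le31$ and $s\le28$, so
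$$D'-n-x\ge\lceil(683+s)/8\rceil-7-4\lceil s/2\rceil\ge26 .$$

Now suppose $t>0$, so that $k=r+1\ge8$ and $\tau\le(2-3/k)z$. Then $2\varphi\ge z-5r>0$, whether or not $x$ vanishes. If $w>x$, the left side of (7.5) is at least $2\varphi+1\ge z-5k+6\ge(k-2)(k+1)/2$. (For $k=8$, use $z>61$.) This proves (7.5). Moreover $s\le(2+2/r)z\le n-r$, so $s'\le0$.

By (7.5), $w\le(k-1)(z-1)$, which gives condition (1) of Proposition 5.1. Condition (2) follows from $B(r-1,k)$ provided $w\le(k-1)d''/4$. For $r\ge5$ this is now clear. For $r=4$ it follows from $w\le2s+9-3z\le(k-1)z/2+9$.

It remains to consider $t=0$ and $\varphi<0$. Keep $n$ and $m$, but take $d'=n+x\le D'$. This lowers $d''$, so the splitting remains admissible and $\epsilon\ge D'-n-w$ still holds. By (R2) we have $d\ge(k+1)z$, and $d''\ge d/2-2r+1$. So (2.2) follows from $2(k+1-r)z\ge(r-2)(k-2)+32$. Finally, $w\le d''+4r-2-n\le d''$, so $B(r-1,k)$ applies as before.

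### 7.4. Cubics and the sporadic cases

In the remaining cases we give $(D',n,m)$ explicitly. They satisfy (7.2), with $m$ even, and:

- (a) $D'\ge n\ge\max(s_+-m+1,\ r)+rm/2$;
- (b) $(r-1)m\ge D'-\lceil D_-/r\rceil$;
- (c) $D_--D'\ge m+r-2$, and (2.1) holds for $d''=D_--D'$.

Condition (a) gives $x=0$ and $s'\le0$. Conditions (b) and (c) show that $(d'',s'')$ is a type passing through $n$ general points.

| $r$ | $k$ | $a$ | $D_-$ | $s_+$ | $D'$ | $n$ | $m$ |
|---|---|---|---|---|---|---|---|
|4|4|35|22|5|12|12|2|
|4|5|70|30|7|19|16|4|
|4|6|126|41|10|28|19|6|
|4|7|210|54|14|38|27|8|
|4|8|330|70|18|51|35|12|
|4|9|495|88|22|67|41|16|
|5|4|56|40|8|21|17|4|
|5|5|126|61|12|36|23|6|
|5|6|252|91|18|56|37|10|
|5|7|462|131|27|83|60|14|
|5|8|792|183|37|123|75|22|
|6|4|84|68|11|32|23|4|
|6|5|210|114|19|59|40|8|
|6|6|462|183|31|103|65|16|
|6|7|924|285|48|169|104|26|

Secant lines occur only in the last three rows, where $(t,\tau)\le(8,12),(15,21),(27,34)$ respectively. In each, $t\le D'-n-\tau+1$ and $4t\le d'$. So $w=0$, and $B(6,k-1)$ applies to $X'$.

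For $k=3$ and any $r\ge4$, take
$$m=2\lceil(r+4)/12\rceil,\qquad n=\lfloor(a+1)/2\rfloor,\qquad D'=a+m-1-n .$$
For $r\le11$, condition (a) is a direct check. For $r\ge12$ it follows from $s_+\le(a-3)/4$ and $m\le(r+15)/6$. Condition (b) follows from $12(r-2)m\ge2r^2+3r-11$. Condition (c) follows from $D_--D'\ge(b-r+1)/2-m$ and $m\le r-2$.

### 7.5. Curves of small degree

Suppose that in Section 7.2 or 7.4 we have $t=x=0$ and $D'-\tau<n$. Then $\tau>0$, so $E\le0$. Write $d_0''$ and $n_0$ for the values of $d''$ and $n$ chosen there. In every case
$$(k-1)(n_0-1)<a\qquad\text{and}\qquad s+r<n_0 .$$
(For $(r,k)=(4,3)$, note that $E\le0$ forces $s\le3$.)

Let $m\ge0$ be least with $d_0''\ge(r-1)(s+1-m)$, and take $n=d'$, where
$$d'=\begin{cases}d-d_0''&\text{if }m\ge2,\\ \max\{d-d_0'',\ s+1+m(r-1)\}&\text{if }m\le1.\end{cases}$$
If $m\ge2$, then $d'\ge rm+s''-r+3$. So in all cases the degree condition of Remark 5.2 holds, and $(d'',s'')$ is a type.

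This type passes through $n$ general points. Indeed, either $d''=d_0''$ and (2.1) applies, or $n\le s''+r+1$. Since $d'<n_0$, we have $\chi'\le a$. Neither $d''$ nor $m$ has increased, so $\lambda=\chi''\le b$. Remark 5.2 now completes the inductive step for $r\ge4$.

## 8. Space curves

Now $r=3$ and $\Sigma=Q$ is a smooth quadric, so $a=N(3,k-2)$ and $b=(k+1)^2$. We describe curves by their degree and genus.

### 8.1. Quadric sections

**Lemma 8.1.** *Let $C\not\subset Q$ be a smooth nondegenerate curve of degree $d$, and let $F_1,F_2$ be independent sections of $\mathcal O_Q(\alpha_1,\alpha_2)$. The two points cut on $Q$ by a general line meeting $C$ impose independent conditions on $\langle F_1,F_2\rangle$. The same holds for a general secant line if $d>\max(\alpha_1+\alpha_2,3)$.*

*Proof.* Identify $\mathbb P^3$ with the space of $2\times2$ matrices and $Q$ with the singular ones. Projection from $p\notin Q$ defines the involution $\iota_p(x,y)=(p^{-1}y,px)$ of $Q=\mathbb P^1\times\mathbb P^1$. Put $\Delta_p=F_1\iota_p^*F_2-F_2\iota_p^*F_1$. It has bidegree $(\alpha_1+\alpha_2,\alpha_1+\alpha_2)$ and vanishes on the fixed conic of $\iota_p$.

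If the first assertion fails, then $\Delta_p=0$ for general $p\in C$. Suppose the second fails. Projection of $C$ from a general $p\in C$ is birational [Ha, IV.3], so the cone over $C$ from $p$ cuts a reduced curve of bidegree $(d-1,d-1)$ on $Q$. The section $\Delta_p$ vanishes on this curve too, so again $\Delta_p=0$.

Thus $F_1/F_2$ is invariant under the connected group generated by the maps $\iota_{p'}\iota_p=(p'^{-1}p,\ p'p^{-1})$. As $C$ is nondegenerate, neither projection of this group lies in a Borel subgroup. So it surjects onto both factors $\mathrm{PGL}_2$. A Borel subgroup of it fixes a point of the first $\mathbb P^1$ and has a dense orbit on the second. Hence the group has a dense orbit on $Q$, and $F_1/F_2$ is constant, a contradiction. ∎

**Lemma 8.2.** *If $C$ is a general BN-curve that is not an exception in Theorem 2.1(c), then any $2d-1$ points of $C\cap Q$ are general. If $C$ is a general rational curve, then $C\cap Q$ imposes as many conditions as possible on any given linear system.*

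*Proof.* By Theorem 2.1(c), the ordered quadric sections sweep out a variety $Z\subset Q^{2d}$ of codimension at most one. The pairs $(C,p)$ with $p\in C\cap Q$ form an irreducible family, so monodromy is transitive on the points. If forgetting one point were not dominant, $Z$ would be pulled back along that projection. It would then be pulled back along all $2d$ such projections, which is absurd.

For rational curves of degree at most $3$, all the points are general. In higher degree, degenerate to a twisted cubic with $1$-secant lines and use Lemma 8.1. ∎

### 8.2. Three degenerations

Let $D=d+t$ and $D'=d'+t'$. Put $e=D-D'$ and $G=(g+t)-(g'+t')$, so that
$$\lambda=2D'+ke-G.\tag{8.1}$$
We choose $X''\subset Q$ of degree $e$, through $n$ points of $X'\cap Q$, in one of three ways.

**(D)** For $g<0$, take $e$ disjoint rulings. Of these, $-G$ are lines of $X$, and $n=e+G$ meet the rational component of $X'$. If that component has degree $d_0$, we need $0\le n\le2d_0$.

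**(P1)** Take a curve of bidegree $(1,e_0-1)$ through at most $2e_0-1$ points. Add $t''=e-e_0$ rulings joining it to the core of $X'$; these are secant lines of $X$. Here $n=G+1$. If the first curve meets the core at most $e_0+1$ times, their union has $H^1(T)=0$ and is a BN-curve.

**(P2)** For $t=0$ and $e<G\le4e-8$, take a curve $C''$ of bidegree $(2,e-2)$ through $n=G-e+4$ points. We need
$$n+g'\le d'+2\lfloor d'/3\rfloor,\qquad\text{or}\qquad (d',n)=(3,6).\tag{8.2}$$

To justify (P2), note that $C''$ is nonspecial, hence good, and passes through $n\le 3e-4$ general points of $Q$. Build $C_0'$ from a twisted cubic $R_0$ meeting $C''$ five times (six if $(d',n)=(3,6)$). Add $d'\bmod 3$ lines and $\lfloor d'/3\rfloor-1$ twisted cubics. Each line meets $R_0$ once or twice, and $R_0\cup C''$ at most twice. Each cubic meets $R_0$ between one and five times, and $R_0\cup C''$ at most six times. Condition (8.2) says that genus $g'$ and $n$ points of contact can be reached in this way. Attaching the $6$-secant cubics last, Lemmas 2.2 and 2.3 apply.

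In all three cases, the sections of $\mathcal O_Q(k)$ vanishing on $X''$ form a complete linear system of dimension $\max(0,b-\chi_k(X''))$. By Lemmas 8.1 and 8.2, the other points of $X'\cap Q$ avoid $X''$ and impose as many conditions as possible, provided that:

- the core of $X'$ is not exceptional;
- in (P1) and (P2), the core, of degree $\delta$, carries at most $2\delta-2$ of the $n$ points or is a twisted cubic;
- $d'>2k-e$ if $t'>0$.

Under these conditions, Lemma 2.4 applies to every admissible splitting.

### 8.3. Nonspecial curves with room to spare

We prove $B(3,k)$, and also $A(3,k)$ for nonspecial types with $E\le2-k$.

**The case $k\ge6$.** Put $S'=S(3,k-2)$ if $t>0$, and $S'=0$ if $t=0$. Then $E\le-S'-(k-3)$. Use (P1) with
$$t''=\min(t,e-2),\qquad g'=\max(g-e_0,0).$$
Let $e$ be least with $e\ge e_1:=\min(t+2,\lfloor2k/5\rfloor+3)$ and $\chi'\le a-S'$. Since $X'$ is nonspecial, $2D'\le(k^2+3k+8)/3$.

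If $e=e_1$, then $G\ge e-2$, and (8.1) gives $\lambda\le b$. If $e>e_1$, then $\chi'\ge a-S'-(k-3)$, and again $\lambda\le b$.

Next, $d'\ge k+1$. If $e_0=2$, this holds because (R2) gives $d\ge k+3$. Otherwise $t'=0$ and $e>e_1$, and it follows from $\chi'\ge a-S(3,k)$. As $G\le e$, (8.1) now gives $e\le k+1$, so $n\le2d'-2$.

If $t'>0$, then $d'=d-2$, $\ 4t'\le d'+4$ and $t\ge e-1$. So $d'+e\ge5e-10>2k$, as required.

**The cases $k\le5$.** Here $S(3,k)=k-2$. Use (P1) with $t'=0$ and the following $X'$. By (R2), $d\ge4,5,7$ for $k=3,4,5$, and the conditions of Section 8.2 are immediate.

| $k$ | case | $(d',g')$ |
|---|---|---|
|3| all | $(3,0)$ |
|4| $\chi\le32$ and $(D,s)\ne(9,0)$ | $(3,0)$ |
|4| $\chi=33$ | $(4,0)$ |
|4| $(D,s)=(9,0)$ and $d\ge8$ | $(6,3)$ |
|5| $s=0$ | $(6,3)$ |
|5| $s=-1$ | $(5,1)$ if $D\le11$; $(7,3)$ if $D=12$ |
|5| $s\le-2$ | $(5,0)$ if $\chi\le52$; $(6,0)$ if $\chi=53$ |

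The only case left is $k=4$ and $(d,g,t)=(7,4,2)$. Take $X'$ a twisted cubic. Take $X''$ an elliptic quartic through four points of $X'\cap Q$, together with two rulings of one family. The other two points are independent on $\mathcal O_Q(2,0)$, so $h_4\le3+1=N-\chi$.

### 8.4. Negative genus with room to spare

Let $g<0$ and $E\le2-k$. Use (D) with $g'=\min(g+2,0)$, and with $e\ge-G$ least such that $\chi'\le a$. Note that $a-1=(k-2)(k^2+2k+3)/6$.

If $e=-G$, then $n=0$ and $\lambda\le(k^2+2k+3)/3+2k+2\le b$. Otherwise $\chi'\ge a-(k-3)$, so $\lambda\le b$. In that case $d'>(k^2+2k-9)/6$ and $d_0>(k^2-4k+9)/6$. Then (8.1) gives $n\le(2k+4)/3\le2d_0$.

### 8.5. The remaining curves

Now $t=0$, and either $X$ is special or $E>2-k$. Call $(d',g')$ *critical* if $\chi'=a$, $\ g'\ge2-k$ and $\rho\ge0$. For $k=3$ we keep only $(3,0)$, and for $k=4$ we discard $(7,5)$. No critical pair is then exceptional.

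For $k\ge4$, exactly one critical pair has negative genus. Since $k^2+2k+3\not\equiv1\pmod 6$, its genus is at most $-(k-2)/3$. Its rational component has degree $d_0\ge(k^2-4k+9)/6$, and $d_0=3$ if $k=4$. So $2d_0\ge(2k+4)/3$.

Except in Case 5 below, let $X'$ be the critical pair with the largest $g'\le\max(g,-1)$, or $(3,0)$ if $k=3$. The splitting is admissible, and
$$ke=b+E-2d'+G.\tag{8.3}$$

**Case 1: $G<0$.** Use (D). If $k=3$, then $d=6$ and $n\in\{1,2\}$. If $k\ge4$, then
$$G\ge-\tfrac{2k+2}3\qquad\text{and}\qquad \tfrac{k^2+2k-3}3\le2d'\le \tfrac{k^2+2k+1}3 .$$
So (8.3) gives $kn\ge E>-k$ and $n\le(2k+4)/3$.

**Case 2: $g'<0\le G$.** Here $G\le k-3$, and $e>(2k+1)/3$ by (8.3). Use (P1), through $\max(g,0)+1$ points of the rational component and one point of each line of $X'$ that is not a line of $X$. Since $g<2(k-2)/3$, we have $g\le e$ and $g+3\le2d_0$.

**Case 3: $g'\ge0$ and $k\le8$.** Let $(d^*,s^*)$ be the critical type of largest genus.

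| $k$ |3|4|5|6|7|8|
|---|---|---|---|---|---|---|
| $(d^*,s^*)$ |(3,0)|(6,0)|(9,2)|(11,2)|(13,0)|(16,0)|
| $s_+$ |2|3|4|5|6|7|
| lower bound on $d$ if $s>0$ |6|9|11|14|17|20|
| largest $n$ allowed by (8.2) |6|7|7|7|11|13|

If $X$ is nonspecial, (8.3) gives $e\ge\max(2,k-3)$, and so $G\le e$. If $X$ is special, then $X'$ has type $(d^*,s^*)$, with $e\ge2$ and $G=e+s-s^*$.

When $G\le e$, use (P1). For $k=3$ we have $n\le6$ by (R1). For $k\ge4$ we have $d'\ge k+1$, and (8.3) gives $n\le k+4\le2d'-2$.

When $G>e$, use (P2), with $n=s-s^*+4$. The table gives (8.2). The condition $3e\ge s-s^*+8$ follows from $d\ge3s+3$ and (R2).

**Case 4: $g'\ge0$, $\ k\ge9$ and $E>2-k$.** Here
$$\frac{k^2+2k+3}6\le d'\le\frac{k^2+4k+6}6 ,\tag{8.4}$$
so $e\ge(2k-1)/3$. Either $G\le k-3$, or $X'$ has the largest critical genus and $\rho(X')\le3k-11$. In both cases $3G\le4e+3k-9$, and hence $G\le4e-8$.

If $e\ge d'-3$, then (8.3) and $E\le3k-5$ would give $(k+\frac23)d'\le k^2+9k-11$, contradicting (8.4). So $e\le d'-4$. Use (P1) if $G\le e$, and (P2) otherwise. Condition (8.2) holds because
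$$n+g'=g-e+4\le\frac{4d'+e}3\le\frac{5d'-4}3 .$$

**Case 5: $s>0$, $\ k\ge9$ and $E\le2-k$.** Take $X'$ of type $(d-e,\ s-i)$, where $i=\max(0,\lceil(e-\rho)/3\rceil)$ and $e\ge3$ is least with $\chi'\le a$. Then $G=e+i\le4e-8$.

If $e>3$, then $\chi'\ge a-(k-4)$. This gives $\lambda\le b$ and (8.4). If $e=3$, then (8.4) follows from (R2) and $\chi'\le a$, and (8.1) gives $\lambda\le b$. As in Case 4, $e\le d'-4$, so (P1) or (P2) applies.

This completes the induction and proves Theorem 1.2. ∎

## References

[Ba] E. Ballico, *Embeddings of general curves in projective spaces: the range of the quadrics*, Lith. Math. J. 52 (2012).

[BE1] E. Ballico and Ph. Ellia, *Beyond the maximal rank conjecture for curves in $\mathbb P^3$*, in *Space Curves*, Lecture Notes in Math. 1266 (1987).

[BE2] E. Ballico and Ph. Ellia, *The maximal rank conjecture for non-special curves in $\mathbb P^n$*, Math. Z. 196 (1987).

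[Ha] R. Hartshorne, *Algebraic Geometry*, Springer, 1977.

[Hi] A. Hirschowitz, *Sur la postulation générique des courbes rationnelles*, Acta Math. 146 (1981).

[JP] D. Jensen and S. Payne, *Tropical independence II: the maximal rank conjecture for quadrics*, Algebra Number Theory 10 (2016).

[L1] E. Larson, *The maximal rank conjecture*, arXiv:1711.04906.

[L2] E. Larson, *Constructing reducible Brill–Noether curves*, Doc. Math. 27 (2022).

[L3] E. Larson, *On the cohomology of $N_C(-2)$ in positive characteristic*, arXiv:2308.13756.

[LLV] E. Larson, H. Larson and I. Vogt, *Global Brill–Noether theory over the Hurwitz space*, arXiv:2008.10765.

[LV] E. Larson and I. Vogt, *Interpolation for Brill–Noether curves*, Forum Math. Pi 11 (2023).

[V] I. Vogt, *Recent advances in Brill–Noether theory and the geometry of Brill–Noether curves*, arXiv:2602.03660.
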